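# The independence number of a sparse Erdős–Rényi graph: exact ratio and central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large constant $d$, we prove that the limiting independence ratio of $G(n,d/n)$ is given by the one-step replica symmetry breaking formula. We also prove a central limit theorem for the independence number of $G(n,p)$, from large constant average degree up to the threshold $p\asymp(\log n/n)^{2/3}$ for two-point concentration. The proofs apply the cavity method to a self-tuning measure on clusters of nearly maximum independent sets.

## 1. Introduction

In a dense random graph, extremal set parameters tend to be concentrated on two values. This is known for the independence number [BH1], the domination number [BWZ] and, most recently, the isolation number [Pl]. The proofs use the second moment method, and they stop at or before $p\approx n^{-2/3}$. What are the value and the limit law of such a parameter in sparser graphs? We study this question for the oldest example, the independence number $\alpha$.

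### Previous results

**The value.** Frieze [F] proved that for every $\varepsilon>0$, if $d_\varepsilon\le d=np=o(n)$, then with high probability (whp)
$$\Big|\alpha(G(n,p))-\frac{2n}{d}\big(\log d-\log\log d+1-\log 2\big)\Big|\le\frac{\varepsilon n}{d}.\tag{1}$$
Dani and Moore [DM] sharpened the lower bound. Bayati, Gamarnik and Tetali [BGT] proved that for fixed $d$, the ratio $\alpha(G(n,d/n))/n$ converges in probability to a constant $\alpha_*(d)$. For $d\le e$, leaf removal determines this constant [KS].

For large $d$, statistical physics predicts a one-step replica symmetry breaking (1RSB) formula [MP, BKZZ], and interpolation [FL, PT] gives the corresponding upper bound. Ding, Sly and Sun [DSS] proved the prediction for random *regular* graphs of large degree, and named Erdős–Rényi graphs as a goal. The Mézard–Parisi formula has recently been proved for $K$-SAT and diluted spin glasses [P1, P2]. It is an infimum over hierarchies of arbitrary depth and does not say when one step suffices.

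**The fluctuations.** Bohman and Hofstad [BH1, BH2] proved two-point concentration for $p\gg(\log n/n)^{2/3}$. They found the order of the fluctuations for $p>n^{-3/4+\varepsilon}$ and for constant $np$, and left the range $(\log n)/n<p<n^{-3/4}$ open. For constant $d<e$, the independence number is $n$ minus the matching number up to an error bounded in probability, so it is asymptotically normal by [GKSS]. To our knowledge, no limit law was known for $e<np\le n^{1/4}$.

### New results

Let $\lambda>1$ and let $\pi$ be a probability measure on $[0,1]$. Take independent variables $X,X_1,X_2,\dots\sim\pi$ and $N\sim\mathrm{Poisson}(d)$, and put $P=\prod_{i\le N}(1-X_i)$. Define
$$\Phi_d(\lambda,\pi)=\frac{\mathbb E\log\big(1+(\lambda-1)P\big)-\frac d2\,\mathbb E\log\big(1-(1-\lambda^{-1})X_1X_2\big)}{\log\lambda}.$$
The *survey propagation equation* is
$$X\overset{\rm law}=\Psi_\lambda(P),\qquad \Psi_\lambda(P):=\frac{\lambda P}{1+(\lambda-1)P}.\tag{2}$$

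**Theorem 1.** There is an absolute constant $d_0$ such that, for every $d\ge d_0$,
$$\alpha_*(d)=\min_{\lambda>1,\ \pi}\Phi_d(\lambda,\pi).$$
The minimum is attained at a solution $(\lambda_*,\pi_*)$ of (2).

**Theorem 2.** Let $G\sim G(n,p)$ and $\alpha=\alpha(G)$.

(a) If $np\to d\in[d_0,\infty)$, then $\operatorname{Var}\alpha/n\to\sigma_d^2\in(0,\infty)$ and $(\alpha-\mathbb E\alpha)/\sqrt n\Rightarrow\mathcal N(0,\sigma_d^2)$. The constant $\sigma_d^2$ is given by (19).

(b) If $d=np\to\infty$ and $p\ll(\log n/n)^{2/3}$, then, with $\sigma^2=8n(\log d)^2/d^3$,
$$\alpha-\mathbb E\alpha=-\frac{4\log d}{d^2}\big(|E(G)|-\mathbb E|E(G)|\big)+o_{\mathbb P}(\sigma).$$
In particular, $(\alpha-\mathbb E\alpha)/\sigma\Rightarrow\mathcal N(0,1)$.

The upper limit on $p$ in (b) is best possible, by [BH2]. We do not compute $d_0$. Some restriction is expected in Theorem 1, since the 1RSB formula is believed to fail at small degrees above the leaf-removal range. The analogous questions for domination and isolation are not settled here.

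### Method

The overlap gap [CE, GS] divides the nearly maximum independent sets into clusters. We weight each cluster by a function of its size whose logarithmic slope varies slowly and whose values are capped. The cap prevents the measure from condensing on a few clusters. Vertex symmetry then forces a typical cluster to sit where the slope has the correct value. The logarithm of the total weight tracks $\alpha$ to within $o(\sigma)$ after rescaling, and its response to adding an edge or a vertex can be computed.

Combining a cluster decomposition with the cavity method goes back to Talagrand's work on the $p$-spin model [T]. Apart from textbook tools, we use only (1) and the existence of $\alpha_*(d)$.

## 2. Clusters and frozen vertices

Sections 2 and 3 cover both regimes of Theorem 2. Fix a small $\varepsilon>0$, and assume that $d\ge d_0(\varepsilon)$ and $n$ is large. Constants in $O(\cdot)$ and $\lesssim$ are absolute, and $o(\cdot)$ refers to $n\to\infty$. *Negligible* means $n^{-\omega(1)}$. We write $\partial v$ for the neighbourhood of $v$, and $m$ for a median of $\alpha$.

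Define $\rho$ by $d\rho/2=\log(e/\rho)$, and put
$$L=\log d,\quad u=\frac{\varepsilon n}d,\quad \beta=e^{-d\rho}=\frac{\rho^2}{e^2},\quad \lambda_0=\frac\rho\beta,\quad \sigma=\frac{\sqrt{8n}\,L}{d^{3/2}}.$$
As $d\to\infty$, we have $d\rho/2-(L-\log L+1-\log2)\to0$. In both regimes $\sigma\to\infty$, $\sigma=o(u)$ and $u\ge n^{0.6}$.

A *large set* is an independent set of size at least $\rho n-4u$.

**Lemma 3.** There is an absolute constant $C_1$ such that, except with negligible probability:

1. $|\alpha-\rho n|\le u$, and all degrees are at most $u/10$.
2. There are at most $e^{6Lu}$ large sets.
3. Any two large sets $I,J$ satisfy $|I\cap J|\le C_1u$ or $|I\triangle J|\le C_1u$.
4. If $I$ is large, $A\subseteq I$ and $|A|\le(C_1+10)u$, then fewer than $10u$ vertices outside $I$ have no neighbour in $I\setminus A$.

*Proof.* Part 1 follows from (1) and the Azuma and Chernoff inequalities.

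The expected number of independent $k$-sets is at most $\exp\big(k[\log(en/k)-p(k-1)/2]\big)$. For $k\ge\rho n-4u$ the bracket is at most $2.1\varepsilon$, and for $k\ge\rho n+u$ it is negative. So the expected number of large sets is at most $e^{5Lu}$, which gives part 2.

For part 3, by passing to subsets it suffices to treat sets of size $k=\lceil\rho n-4u\rceil$. Let $\mathsf H$ be the binary entropy function. Given that $I$ is independent, the expected number of independent $J$ with $|I\cap J|=\theta k$ is at most
$$\binom k{\theta k}\binom n{(1-\theta)k}(1-p)^{\binom k2-\binom{\theta k}2}\le\exp\Big(k\Big[2\mathsf H(\theta)-\theta(1-\theta)\log\frac{en}k+O(\varepsilon)\Big]\Big).$$
If $j=k\min(\theta,1-\theta)\ge u$, then $k\mathsf H(\theta)=O(j\log(L/\varepsilon))$, so the exponent is at most $-Lj/3+O(Lu)$. A union bound excludes all $j$ above a large absolute multiple of $u$.

For part 4, fix $I$ with $|I|\le\rho n+u$. There are at most $e^{Lu}$ choices of $A$. Each outside vertex independently has no neighbour in $I\setminus A$ with probability $O(\beta)$. The probability that at least $10u$ do so is at most $(O(\beta n/u))^{10u}\le e^{-8Lu}$. Take a union bound. ∎

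Call a graph with these properties *good*. All random quantities below are set to zero on other graphs. The quantities whose expectations we take are polynomially bounded, so this causes negligible errors, which we omit.

Lemma 3 also holds, with the same $\rho$ and $u$, for $G(n',p')$ with $n'=n+o(u)$ and $p'=p(1+o(1/L))$. Everything that follows therefore applies to these nearby models, with all parameters unchanged.

In a good graph, the relation $|I\triangle J|\le C_1u$ is an equivalence relation on large sets. Its classes are the *clusters*. If $H$ is obtained by deleting vertices or adding edges, its clusters lie in distinct clusters of $G$, and we identify them accordingly.

Let $a_H(C)$ be the largest size of a set of $H$ in the cluster $C$, and call the sets attaining it *optimal*. Their intersection $F_H(C)$ is the *frozen set*. We write $\chi_H(v)=\mathbf 1\{v\in F_H(C)\}$, suppressing $C$.

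**Lemma 4.** In any induced subgraph of a good graph, each frozen set has size $\rho n+O(u)$. Frozen sets of distinct clusters share at most $C_1u$ vertices.

*Proof.* The second claim is part 3 of Lemma 3. For the first we adapt an argument of Hajnal [H].

List the optimal sets as $I_1,I_2,\dots$, each of size $a$. Let $U$ and $F$ be the union and intersection of an initial segment of the list. We show by induction that
$$|U|+|F|\ge2a\qquad\text{and}\qquad|I_1\setminus F|<10u.$$

Let $J$ be the next set. The set $(J\cap U)\cup F$ is independent. Its size is at most $a$, since otherwise it would be a larger member of the same cluster. Hence $|F\setminus J|\le|J\setminus U|$, so the first inequality holds for $U'=U\cup J$ and $F'=F\cap J$.

No vertex of $U'$ has a neighbour in $F'$, and $|I_1\setminus F'|\le(C_1+10)u$. Part 4 of Lemma 3 now gives $|I_1\setminus F'|\le|U'\setminus I_1|<10u$. ∎

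Call $C$ *high* if $a_H(C)\ge\rho n-3u$. A high cluster survives the deletion of up to $u$ vertices. For such a cluster,
$$a_{H-v}=a_H-\chi_H(v),\qquad a_{H+vw}=a_H-\chi_H(v)\chi_H(w).\tag{3}$$
Let $\partial v=\{v_1,\dots,v_k\}$, $H_0=H-v$ and $H_i=H_{i-1}-v_i$. Since $a_H=\max(a_{H_0},a_{H_k}+1)$, we obtain a telescoping recursion of the kind used by Weitz [W]:
$$\chi_H(v)=\mathbf 1\{a_{H_k}=a_{H_0}\}=\prod_{i\le k}\big(1-\chi_{H_{i-1}}(v_i)\big).\tag{4}$$

A *new vertex* is joined to each old vertex independently with probability $p$.

**Lemma 5.** Let $H$ be an induced subgraph of a good graph, with $n+O(u)$ vertices. Let $U\subseteq V(H)$ be the union of the neighbourhoods of $k\in\{1,2\}$ new vertices, and put $\ell(C)=a_H(C)-a_{H-U}(C)$. For any $j\le4$ distinct high clusters and any $0\le\theta\le\rho$,
$$\mathbb E\,\theta^{\sum_C\ell(C)}=(1+O(\varepsilon))\,\beta^{jk},$$
where the sum is over these clusters and $0^0=1$.

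*Proof.* Reveal $|U|$, which is at most $u$ outside a negligible event. Delete the vertices of $U$ in random order. By Lemma 4, given the earlier steps, the next vertex lies in at least one of the $j$ current frozen sets with probability $j\rho+O(\varepsilon/d)$. Since $\theta\rho\le\varepsilon/d$, each step multiplies the expectation by $1-j\rho+O(\varepsilon/d)$. Now average over $|U|$, which is binomial with mean $kd+O(\varepsilon)$. ∎

**Lemma 6.** For an integer $1\le r\le u$, the probability that fewer than $d^{r/2}$ clusters have $a_G(C)\ge\alpha-r$ is at most $d^{-r/4}$, up to a negligible term.

*Proof.* Let $\mathcal E$ be this event, intersected with the event that $G$ is good. Delete $r$ random vertices one at a time, obtaining $G=G_r\supset\dots\supset G_0$.

On $\mathcal E$, choose $C$ with $a_G(C)=\alpha$. With conditional probability at least $(\rho/2)^r$, every deleted vertex is frozen in $C$ when it is deleted. In that case $a_{G_0}(C)=\alpha-r$. So $C$ is among the $d^{r/2}$ highest clusters of $G_0$, however ties are broken.

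Now reverse time. By Lemma 5, a given high cluster of $G_0$ gains one at each of the $r$ vertex additions, with $G$ good, with probability at most $(2\beta)^r$. Thus
$$\mathbb P(\mathcal E)\le d^{r/2}(4\beta/\rho)^r\le d^{r/2}\rho^r\le d^{-r/4}.\qquad∎$$

## 3. A self-tuning measure on clusters

Choose integers $W\to\infty$ with $W=o(\sigma)$ and $W\le\log n$. Put $K=d^W$ and $Y=10L$. Define a continuous convex function $\psi$ by
$$\psi(t)=0\quad(t\le0),\qquad\psi'(t)=\min\{\log\lambda_0-1+t/W,\ Y\}\quad(t>0).$$
For real $s\ge\rho n-2u$, put $t=t_C=s-a_G(C)$ and
$$Z=\sum_Ce^{-\psi(t_C)},\qquad \mu(C)=\frac{e^{-\psi(t_C)}}{K+Z},\qquad f_s(G)=\log\Big(1+\frac ZK\Big).$$
We write $\langle g\rangle=\sum_C\mu(C)g(C)$. The measure $\mu$ has total mass at most one, and its atoms are at most $1/K$. Clusters that are not high have total weight at most $e^{6Lu-\psi(u)}\le e^{-3Lu}$, so we ignore them.

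Raising $a(C)$ by one multiplies the weight of $C$ by
$$\Lambda(t)=e^{\psi(t)-\psi(t-1)}\in[1,e^Y],$$
a nondecreasing function of $t$. Put $\varphi_0(t)=\min\{e^{8t_+/W},n^{40}\}$. Then $\Lambda\le\lambda_0\varphi_0^{1/8}$.

**Lemma 7.** There is an absolute constant $C_2$ such that, uniformly in $s$:

(a) $\mathbb E\langle\varphi_0(t)\rangle=O(1)$;

(b) $\mathbb E\,\mu\big(|t/W-1|>2C_2\varepsilon\big)=o(1)$.

*Proof.* Add a new vertex $v$ to $G$, and let $\xi=\xi_C$ indicate that $v$ is frozen in the enlarged graph. The denominator $K+Z$ is multiplied by
$$D=1+\langle(\Lambda-1)\xi\rangle.$$
In the enlarged graph, every cluster has a fraction $(1+O(\varepsilon))\rho$ of its vertices frozen. By vertex symmetry, every polynomially bounded $\varphi\ge0$ therefore satisfies
$$\mathbb E\frac{\langle\varphi(t)\Lambda(t)\xi\rangle}D=(1+O(\varepsilon))\,\rho\;\mathbb E\frac{\langle\varphi(t+1)(1-\xi)\rangle}D.\tag{5}$$
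Indeed, the two expectations are the contributions to $\mathbb E\langle\varphi(t+1)\rangle$ in the enlarged graph from clusters in which $v$ is frozen and not frozen, respectively.

Given $G$, Lemma 5 yields $\mathbb E\xi_C=(1+O(\varepsilon))\beta$ and $\mathbb E[D\mid\xi_C=1]\le1+2\beta\langle\Lambda\rangle+e^Y/K$. By Jensen's inequality, the left side of (5) is at least
$$(1-O(\varepsilon))\,\mathbb E M_\varphi,\qquad M_\varphi:=\frac{\beta\langle\varphi\Lambda\rangle}{1+2\beta\langle\Lambda\rangle}.\tag{6}$$
For nondecreasing $\varphi$, Chebyshev's association inequality gives $\langle\varphi\Lambda\rangle\ge\langle\varphi\rangle\langle\Lambda\rangle$. Distinguishing whether $\beta\langle\Lambda\rangle\ge\varepsilon$, we get
$$M_\varphi\ge\min\big\{\tfrac\varepsilon2\langle\varphi\rangle,\ (1-2\varepsilon)\beta\langle\varphi\Lambda\rangle\big\}.\tag{7}$$

*Part (a).* Let $A$ be a large absolute constant. For $t\ge(\log A+2)W$ we have $\Lambda(t)\ge A\lambda_0$. So (7) gives $M_{\varphi_0}\ge\frac12A\rho\,(\langle\varphi_0\rangle-e^{16}A^8)$. The right side of (5) is at most $2\rho\,\mathbb E\langle\varphi_0\rangle$. Comparing the two bounds proves (a).

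*Upper tail in (b).* Let $\varphi$ rise linearly from $0$ at $t/W=1+C_2\varepsilon$ to $1$ at $t/W=1+2C_2\varepsilon$, and be constant elsewhere. Then $\varphi(t+1)=\varphi(t)+o(1)$, and $\Lambda\ge\lambda_0e^{C_2\varepsilon-1/W}$ wherever $\varphi>0$. Dividing (5)–(7) by $\rho$ gives
$$(1-O(\varepsilon))\,e^{C_2\varepsilon}\,\mathbb E\langle\varphi\rangle\le\mathbb E\langle\varphi\rangle+o(1).$$
For large $C_2$ this forces $\mathbb E\langle\varphi\rangle=o(1)$. Together with (a) and Hölder's inequality, it also shows that $\langle\Lambda\rangle\le3\lambda_0$ whp.

*Lower tail in (b).* Let $\varphi$ fall linearly from $1$ at $t/W=1-2C_2\varepsilon$ to $0$ at $t/W=1-C_2\varepsilon$, and be constant elsewhere. Since $D\ge1$, the left side of (5) is at most $(1+O(\varepsilon))e^{-C_2\varepsilon}\rho\,\mathbb E\langle\varphi\rangle$. On the other hand, whp
$$\mathbb E[(1-\xi_C)/D\mid G]\ge1-2\beta-2\beta\langle\Lambda\rangle\ge1-\varepsilon.$$
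So the right side of (5) is at least $(1-O(\varepsilon))\rho\,(\mathbb E\langle\varphi\rangle-o(1))$. Again $\mathbb E\langle\varphi\rangle=o(1)$. ∎

The next lemma converts information about $f_s$ into information about $\alpha$.

**Lemma 8.** Let $\sigma\le R=o(u)$ and suppose that $\alpha-m=O_{\mathbb P}(R)$. Suppose that a deterministic $y=O(L)$ satisfies
$$\int_{\alpha-AR}^{\alpha}\big|\langle\psi'(t)\rangle-y\big|\,ds=o_{\mathbb P}(LR)\quad\text{for every fixed }A.\tag{8}$$
Then, for every fixed $A$, and hence also for $A\to\infty$ sufficiently slowly,
$$\sup_{|s-m|\le AR}\big|f_s-y(\alpha-s)_+\big|=o_{\mathbb P}(LR).$$

*Proof.* For almost every $s$ we have $-\partial_sf_s=\langle\psi'(t)\rangle\le Y\langle1\rangle$. By Lemma 7(b), $\mathbb E[\langle1\rangle;\,\alpha\le s-4W]=o(1)$ uniformly in $s$. Consequently, on the event $|\alpha-m|\le AR/2$,
$$f_{m+AR}=o_{\mathbb P}(1)\qquad\text{and}\qquad\int_\alpha^{m+AR}\langle\psi'(t)\rangle\,ds=o_{\mathbb P}(LR).$$
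Integrate downwards from $m+AR$ and use (8). Finally, enlarging $A$ makes the probability of this event arbitrarily close to one. ∎

## 4. Growing degree: proof of Theorem 2(b)

For a pair $vw$, write $\Delta f_s=f_s(G+vw)-f_s(G-vw)$. By (3),
$$\Delta f_s=\log(1-b),\qquad b=\big\langle(1-\Lambda(t+1)^{-1})\,\chi(v)\chi(w)\big\rangle_{G-vw}.\tag{9}$$

**Step 1: moments of $b$.** Let $H=G-v-w$, and define $\ell(C)$ as in Lemma 5, with new vertices $v$ and $w$. If both are frozen in $G-vw$, then $a_{G-vw}=a_H+2-\ell$ and $\ell\le1$. Put $\bar\Lambda=\max(1,\Lambda/\lambda_0)$. It follows that
$$b\le\lambda_0^2\,\langle\bar\Lambda^2\lambda_0^{-\ell}\rangle_H.$$
Expand the $j$th power, for $j\le4$, and apply Lemma 5 with $\theta=1/\lambda_0$. Tuples with a repeated cluster contribute $O(e^{8Y}/K)=o(\rho^8)$. Hence
$$\mathbb Eb^j\le(1+O(\varepsilon))\,\rho^{2j}\,\mathbb E\langle\bar\Lambda^{2j}\rangle_H+o(\rho^8).$$
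Lemma 7 gives $\mathbb E\langle\bar\Lambda^8\rangle=O(1)$ and $\mathbb E\langle\bar\Lambda^4\rangle\le1+O(\varepsilon)$. Also $b\le1-e^{-Y}$, so $|\log(1-b)+b|\lesssim Yb^2$. Therefore
$$\mathbb Eb^2\le(1+O(\varepsilon))\rho^4,\qquad\mathbb E(\Delta f_s+b)^2\lesssim L^2\rho^8=o(\rho^4).\tag{10}$$
The Efron–Stein inequality now gives $\operatorname{Var}f_s\lesssim nd\rho^4\lesssim L^2\sigma^2$, uniformly in $s$.

**Step 2: tightness.** Let $r$ be an integer in $[\sigma,u]$.

- By Lemma 6, $\alpha\ge s+r$ implies $f_s\ge rL/2-WL\ge rL/4$, except with probability $d^{-r/4}$.
- By Lemma 7(a), $\alpha\le s-r$ implies $f_s\le\log2$, except with probability $O(1/\varphi_0(r))$.

Both exceptional probabilities are $O(\sigma^2/r^2)$. So the variance bound gives
$$\min\{\mathbb P(\alpha\ge s+r),\ \mathbb P(\alpha\le s-r)\}\lesssim\sigma^2/r^2.$$
Taking $s=m\pm r$ shows that $\mathbb P(|\alpha-m|\ge2r)\lesssim\sigma^2/r^2$. Deviations beyond $2u$ have negligible probability. Thus $(\alpha-m)/\sigma$ is uniformly integrable.

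**Step 3: linearisation.** By Lemma 6, $\alpha\ge s+4W$ implies $Z\ge K^2$ except with probability $o(1)$, and then $\langle1\rangle=1-o(1)$. With Lemma 7(b) and Fubini's theorem, this verifies (8) for $R=\sigma$ and $y=L$.

Take $s=m-A_n\sigma$ with $A_n\to\infty$ slowly. Then $\langle1\rangle\to1$ in probability, and Lemma 8 gives
$$f_s=L(\alpha-s)+o_{\mathbb P}(L\sigma).$$
Two frozen vertices are never adjacent. So symmetry, Lemma 4 and Lemma 7(b) give $\mathbb Eb=(1+O(\varepsilon))\rho^2$. Combined with (10), this yields $\mathbb E(\Delta f_s+\rho^2)^2\lesssim\varepsilon\rho^4$. By Efron–Stein,
$$\operatorname{Var}\big(f_s+\rho^2|E(G)|\big)\lesssim\varepsilon L^2\sigma^2.$$

The variable $\alpha+(\rho^2/L)|E(G)|$ does not depend on $\varepsilon$, and $\varepsilon$ is arbitrary in this regime. So this variable lies within $o_{\mathbb P}(\sigma)$ of a constant. By Step 2 the constant may be taken to be its mean. Finally, $\rho^2/L\sim4L/d^2$, and $|E(G)|$ is asymptotically normal with variance $(1+o(1))nd/2$. ∎

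## 5. Constant degree: the structure of the cluster measure

From now on $\varepsilon$ is a small absolute constant and $d$ is fixed. By Azuma's inequality, $\alpha-m=O_{\mathbb P}(\sqrt n)$.

Let $\sqrt n\le R=o(n)$. **In this section $s$ is uniform on $[\alpha-R,\alpha]$, given $G$.** Lemma 7(b) remains true for this $s$, by Fubini's theorem. By Lemma 6, $Z\ge K^2$ whp. We may therefore drop $K$ and normalise $\mu$ to be a probability measure. Its largest atom is $o_{\mathbb P}(1)$. Brackets will also denote averages over several independent clusters, indexed $1,2,\dots$.

Suppose that $H$ is $G$ with a bounded number of vertices deleted. We use two facts throughout.

- Replacing $\alpha(G)$ by $\alpha(H)$ in the choice of $s$ changes the law of $(G,s)$ by $o(1)$ in total variation. So we may treat $(H,s)$ as independent of the edges at the deleted vertices.
- The measures $\mu_G$ and $\mu_H$ have densities with respect to each other that are bounded independently of $n$. So they have the same events of mass $o_{\mathbb P}(1)$.

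### 5.1 The slope concentrates

Let $\theta(t)=\min(t_+/W,2)$. Both $\theta$ and $\psi'-\theta$ are nondecreasing, so
$$\partial_s\langle\theta\rangle=\langle\theta'\rangle-\operatorname{Cov}_\mu(\theta,\psi')\le1/W-\operatorname{Var}_\mu\theta.$$
Integrating over $s$ gives $\mathbb E\operatorname{Var}_\mu\theta\le1/W+2/R=o(1)$.

Put $\lambda=\lambda(G)=\lambda_0e^{\langle\theta\rangle-1}$. By Lemma 7(b), $\lambda=(1+O(\varepsilon))\lambda_0$ whp, and
$$\langle|\Lambda(t)-\lambda|\rangle=o_{\mathbb P}(1),\qquad\langle\psi'(t)\rangle=\log\lambda+o_{\mathbb P}(1).\tag{11}$$
The same holds with $t$ shifted by a bounded amount. Moreover, $\lambda(H)=\lambda(G)+o_{\mathbb P}(1)$.

### 5.2 Frozen sets are stable

**Lemma 9.** For fixed distinct vertices $v,w$, we have $\mathbb E\,\mu\big(\chi_G(v)\ne\chi_{G-w}(v)\big)=o(1)$.

*Proof.* Call $\chi_G(v)-\chi_{G-w}(v)$ the *discrepancy* at $v$. Define
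$$\delta_\pm=\sup_{j\in\mathbb Z}\ \limsup_{n\to\infty}\ \mathbb E\,\mu(\text{discrepancy}=\pm1),$$
where the expectation is taken in $G(n+j,p)$.

Whp $w\notin\partial v$. Condition on this and on $\deg v=k$. List the neighbours of $v$ in random order as $v_1,\dots,v_k$. They are uniformly random and independent of $H_0=G-v$. Put $H_i=H_{i-1}-v_i$, and apply (4) in both $G$ and $G-w$.

*Discrepancy $-1$.* Take the first $i$ with $\chi_{H_{i-1}}(v_i)=1$. Then:

- $v_i$ has discrepancy $+1$ in $H_{i-1}$;
- $a_G=a_{H_{i-1}}$;
- $\chi_{H_{j-1}-w}(v_j)=0$ for all $j>i$.

*Discrepancy $+1$.* Take an $i$ with $\chi_{H_{i-1}-w}(v_i)=1$. Then:

- $v_i$ has discrepancy $-1$ in $H_{i-1}$;
- $a_G=a_{H_{i-1}}+1$;
- $\chi_{H_{j-1}}(v_j)=0$ for all $j>i$.

Since $Z(G)\ge Z(H_0)$, in the first case
$$\mu_G(C)\le\mu_{H_{i-1}}(C)\,\frac{Z(H_{i-1})}{Z(H_0)}.$$
In the second case the same bound holds with an extra factor $2\lambda_0$, outside a set of clusters of mass $o_{\mathbb P}(1)$.

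We first average over $v_{i+1},\dots,v_k$. Each must avoid a frozen set determined before it is chosen. By Lemma 4, this contributes a factor at most $(1-0.9\rho)^{k-i}$.

Next we condition on $(H_{i-1},s,v_i)$ and add back $v_{i-1},\dots,v_1$ one at a time. Each addition multiplies $Z$ by some $D\ge1$. By Lemma 5 and (11), whp the current graph is such that, conditionally on it,
$$\mathbb E(D-1)=(1+O(\varepsilon))\rho,\qquad\mathbb E(D-1)^2=O(\rho^2).$$
Since $1/D\le1-(D-1)+(D-1)^2$, this gives $\mathbb E[1/D]\le1-0.9\rho$. So the ratio $Z(H_{i-1})/Z(H_0)$ contributes a factor at most $(1-0.9\rho)^{i-1}$, up to an additive error $o(1)$.

Sum over $i\le k$ and average over the asymptotically Poisson degree. With
$$\eta=\mathbb E\big[N(1-0.9\rho)^{N-1}\big]=d\beta^{0.9},$$
we obtain $\delta_-\le\eta\delta_+$ and $\delta_+\le2\lambda_0\eta\delta_-$. Since $2\lambda_0\eta^2=O(d^2\rho^{2.6})<1$, both quantities vanish. ∎

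Thus deleting a vertex changes the frozen set of a typical cluster in $o(n)$ places. Repeated use of the lemma also shows that, whp for $C\sim\mu$,
$$a_{G-v}-a_{G-v-\partial v}=c_v,\qquad\text{where }c_v:=\sum_{w\in\partial v}\chi_{G-v}(w).\tag{12}$$

By (11) and (12), we have the following **cavity rule**, valid up to $o_{\mathbb P}(1)$ in total variation:

> When a new vertex $v$ is added, $\chi(v)$ equals $\xi_C=\mathbf 1\{\partial v\cap F(C)=\emptyset\}$, and $\mu$ is reweighted by $\lambda^{\xi}/\langle\lambda^\xi\rangle$. For two new vertices the indicators are $\xi,\xi'$, both computed from the old frozen set, and the weight is proportional to $\lambda^{\xi+\xi'}$.

### 5.3 Distinct vertices decorrelate

Use the inner product $(g,h)=|V(G)|^{-1}\sum_vg(v)h(v)$, and put
$$x_v=\langle\chi(v)\rangle,\qquad z=\chi-x,\qquad r=(\chi,1).$$
Define
$$V=\operatorname{Var}_\mu r,\qquad S^2=\langle(z_1,z_2)^2\rangle,\qquad T=d^2V+dS.$$
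Note that $S^2$ is the average of $\operatorname{Cov}_\mu(\chi(v),\chi(w))^2$ over all $v,w$.

**Lemma 10.** $\mathbb ET^2\to0$.

*Proof.* We first bound the covariance of the indicator $\xi$ of a new vertex. Given $(G,s)$, the kernel $\mathbb E[\xi_1\xi_2]$ equals $Q+o(1)$, where
$$Q=e^{-d(r_1+r_2-(\chi_1,\chi_2))}=k_1k_2\,e^{d(z_1,z_2)},\qquad k=e^{-dr+d(x,x)/2+d(x,z)}.$$
By Lemma 4 and the smallness of atoms, whp the quantities $(x,x)$ and $(x,z)$ are $O(\varepsilon/d)$, and so is $(z_1,z_2)$ for distinct clusters. In particular $k=(1+O(\varepsilon))\beta$.

Let $\Gamma$ be the Hilbert–Schmidt norm of $Q$ on $L^2(\mu)$ after centring in both variables. Then
$$\Gamma\le\operatorname{Var}_\mu k+\|Q-k\otimes k\|_{\rm HS}.$$
The second term is $O(\beta^2dS)+o_{\mathbb P}(1)$. Since $\operatorname{Var}_\mu(x,z)\le(x,x)S\le S/d$, the first is $O(\beta^2d^2(V+S/d))$. Hence
$$\Gamma\lesssim\beta^2T+o_{\mathbb P}(1).\tag{13}$$
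For independent new vertices and any bounded function $g$ of the cluster, we have, given $(G,s)$ and up to $o(1)$,
$$\mathbb E\operatorname{Cov}_\mu(\xi,\xi')^2=\Gamma^2,\qquad\mathbb E\operatorname{Cov}_\mu(g,\xi)^2\le\Gamma\operatorname{Var}_\mu g.\tag{14}$$

*Bounding $S$.* The covariance of two bits with joint law $(p_{ij})$ is $p_{11}p_{00}-p_{10}p_{01}$. Reweighting by $\lambda^{\xi+\xi'}$ multiplies it by a factor between $0$ and $\lambda^2$. Let $G^{++}$ be $G$ with two new vertices. The cavity rule, (13) and (14) give
$$\mathbb E\big(dS(G^{++})\big)^2\lesssim d^2\rho^4\,\mathbb ET^2+o(1).\tag{15}$$

*Bounding $V$.* Here we use negative feedback: a cluster with more frozen vertices is less likely to freeze a new one. Add one vertex $v$, let $V_+$ be the new value of $V$, and put $D=\langle\lambda^\xi\rangle$. By Lemma 9, $r$ changes by $o_{\mathbb P}(1)$.

By symmetry, $\mathbb EV_+^2=\mathbb E[V_+\operatorname{Cov}(r,\chi(v))]$, with the covariance taken in the enlarged graph. Since $(\xi_1-\xi_2)\lambda^{\xi_1+\xi_2}=\lambda(\xi_1-\xi_2)$, the cavity rule gives
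$$0\le\mathbb EV_+^2=\mathbb E\Big[\lambda\operatorname{Cov}_\mu(r,\xi)\,\frac{V_+}{D^2}\Big]+o(1).\tag{16}$$
It also gives $V_+=\frac12\langle(r_1-r_2)^2\lambda^{\xi_1+\xi_2}\rangle/D^2+o_{\mathbb P}(1)$. Hence
$$\Big|\frac{V_+}{D^2}-V\Big|\le\tfrac12\big\langle(r_1-r_2)^2(\lambda^{\xi_1+\xi_2}-1)\big\rangle+4(D-1)V+o_{\mathbb P}(1).$$
By Lemma 5 for up to four distinct clusters, the right side has conditional $L^2$ norm $O(\rho V)+o_{\mathbb P}(1)$. Moreover,
$$\mathbb E[\operatorname{Cov}_\mu(r,\xi)\mid G,s]=\operatorname{Cov}_\mu(r,e^{-dr})+o(1)\le-\tfrac12d\beta V+o(1).$$

Replace $V_+/D^2$ by $V$ in (16), and bound the error using Cauchy–Schwarz, (13) and (14). This gives
$$d\rho\,\mathbb EV^2\lesssim\rho^2\,\mathbb E[V^{3/2}T^{1/2}]+o(1).$$
Multiplying by $d^3/\rho$, we obtain
$$\mathbb E(d^2V)^2\lesssim\rho\,\mathbb ET^2+o(1).\tag{17}$$

Let $\tau=\sup_{j\in\mathbb Z}\limsup_n\mathbb E\,T(G(n+j,p))^2$, which is finite. By (15) and (17), $\tau\lesssim(d^2\rho^4+\rho)\tau$. For large $d$ this forces $\tau=0$. ∎

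We record two consequences.

**(A)** For $j$ uniformly random vertices $w_1,\dots,w_j$, with $j$ fixed, the variables $\chi(w_i)$ are asymptotically independent under $\mu$. Indeed, the average over these vertices of $(\langle\prod_i\chi(w_i)\rangle-\prod_ix_{w_i})^2$ equals
$$\langle(\chi_1,\chi_2)^j\rangle-2\langle(x,\chi)^j\rangle+(x,x)^j.$$
This tends to zero, because $(x,z)$ and $(z_1,z_2)$ tend to zero in mean square.

**(B)** Deleting a vertex changes the vector $x$ by $o_{\mathbb P}(1)$ in mean square. The frozen sets barely change, by Lemma 9. Reweighting $\mu$ by a bounded density $g$ changes $x_w$ by $\operatorname{Cov}_\mu(g,\chi(w))$, whose mean square over $w$ is at most $S\operatorname{Var}_\mu g$.

### 5.4 Uniqueness of the fixed point

Call a solution $(\lambda,\pi)$ of (2) *admissible* if
$$\lambda_0/2\le\lambda\le2\lambda_0,\qquad|\mathbb EX-\rho|\le1/d,\qquad\mathbb EX^2\le1/d.$$
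With $X$ independent of $P$, define
$$\kappa(\lambda,\pi)=\mathbb EX+\frac d2\,\mathbb E\frac{XP}{1+(\lambda-1)(1-X)P}.$$

**Lemma 11.** Two admissible solutions with the same value of $\kappa$ are equal.

*Proof.* Let $(X,X')$ be any coupling of the laws $\pi,\pi'$. Build $(P,P')$ from independent copies of this pair and a common $N$. Put
$$\delta=|\mathbb EX-\mathbb EX'|,\quad\omega=\|X-X'\|_2,\quad\eta=|\log(\lambda/\lambda')|,\quad B=d\delta+\sqrt d\,\omega.$$
Let $A=\|P\|_2=\exp(-d\,\mathbb EX+\frac d2\mathbb EX^2)$, and define $A'$ likewise. The numbers $A$, $A'$ and $\mathbb EP$ are all of order $\beta$. Since $|\mathbb EX^2-\mathbb EX'^2|\le2\omega/\sqrt d$, the Poisson generating function gives
$$\|P-P'\|_2^2=(A-A')^2+2AA'(1-e^{-d\omega^2/2})\lesssim\beta^2B^2.\tag{18}$$

The map $\Psi_\lambda$ is $\lambda$-Lipschitz. Its derivative in $\log\lambda$ lies between $\lambda P(1-3\lambda P)$ and $\lambda P$. So this derivative has mean $\gtrsim\rho$ and $L^2$ norm $\lesssim\rho$. Comparing means in (2) gives $\rho\eta\lesssim\delta+\rho B$, and hence $\eta\lesssim B$.

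Now choose the coupling that minimises $\omega$. By (2), the pair $(\Psi_\lambda(P),\Psi_{\lambda'}(P'))$ is another coupling, so $\omega\lesssim\rho B$. Since $\rho\sqrt d$ is small, it follows that
$$B\lesssim d\delta,\qquad\eta\lesssim d\delta,\qquad\omega\lesssim\rho d\delta.$$

The derivatives of the fraction in $\kappa$ with respect to $X$, $P$ and $\log\lambda$ are bounded in absolute value by $P(1+\lambda P)$, $X$ and $\lambda XP^2$, respectively. Change these arguments one at a time. The second terms in $\kappa(\lambda,\pi)$ and $\kappa(\lambda',\pi')$ then differ by
$$O\big(d(\beta\omega+\rho\beta B+\rho^2\beta\eta)\big)=O(d^2\rho^3\delta)\le\delta/2.$$
The first terms differ by exactly $\delta$. So $\delta=0$, and then $\omega=\eta=0$. ∎

### 5.5 Identification of the limit

Let $B_k(v)$ be the rooted ball of radius $k$ about $v$. Let $\mathcal T$ be the Poisson$(d)$ Galton–Watson tree.

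**Proposition 12.** There is a unique admissible solution $(\lambda_*,\pi_*)$ with $\kappa=\alpha_*(d)$. In probability, $\lambda(G)\to\lambda_*$ and the empirical law of $(x_v)$ converges to $\pi_*$. Moreover, there are deterministic $[0,1]$-valued functions $h_k$ of radius-$k$ balls such that
$$\limsup_n\ \mathbb E\big(x_v-h_k(B_k(v))\big)^2\le2^{-k},$$
and $h_k(\mathcal T)$ converges almost surely to a variable $h(\mathcal T)$ with law $\pi_*$.

*Proof.* **Step 1: a local formula for the size of a cluster.** Call $v$ *regular* for $C$ if (12) holds. A regular vertex lies in all optimal sets if $c_v=0$, in some but not all if $c_v=1$, and in none if $c_v\ge2$.

Suppose that $v$ is regular and $c_v=1$, and let $w$ be its neighbour in $F_{G-v}(C)$. Every optimal set contains exactly one of $v$ and $w$, and both possibilities occur. If $w$ is also regular, it follows that $c_w=1$ and that the corresponding neighbour of $w$ is $v$. So these vertices come in pairs.

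The irregular vertices and their neighbours number $o_{\mathbb P}(n)$. Also, for $C\sim\mu$, whp $a_G(C)=s-O(W)=\alpha-o(n)$. Therefore
$$\alpha_*(d)=\frac1n\sum_v\Big(\mu(c_v=0)+\tfrac12\,\mu(c_v=1)\Big)+o_{\mathbb P}(1).$$

**Step 2: passing to the limit.** Let $\pi^k_G$ be the empirical law of the pairs $(B_k(v),x_v)$. By (B) and Section 5.1, deleting a vertex changes the array $(\lambda,\pi^0_G,\pi^1_G,\dots)$ by $o_{\mathbb P}(1)$ in the product of the weak topologies. The array is tight. Pass to a subsequence on which it converges in law to $(\lambda,\pi^0,\pi^1,\dots)$.

By the cavity rule and (A),
$$x_v(G)=\Psi_\lambda\Big(\prod_{w\in\partial v}\big(1-x_w(G-v)\big)\Big)+o_{\mathbb P}(1).$$
The neighbours of $v$ are asymptotically a Poisson$(d)$ number of uniform vertices of $G-v$.

Let $\Theta$ be a bounded continuous function of the array, and let $g$ be a bounded continuous test function. By symmetry,
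$$\mathbb E\Big[\Theta(G)\int g\,d\pi_G^{k+1}\Big]=\mathbb E\big[\Theta(G-v)\,g(B_{k+1}(v),x_v)\big]+o(1).$$
Since $\Theta$ and $g$ are arbitrary, the limit almost surely satisfies the following recursion. To sample from $\pi^{k+1}$, take $N$ independent samples $(\mathcal T_i,X_i)$ from $\pi^k$, join their roots to a new root, and give that root the value $\Psi_\lambda(P)$. In particular $(\lambda,\pi^0)$ solves (2). It is admissible by Lemma 4 and Section 5.1.

The cavity rule and (A) also give, with marginals computed in $G-v$,
$$\mu(c_v=1)=\frac{\sum_{w\in\partial v}x_w\prod_{w'\in\partial v\setminus\{w\}}(1-x_{w'})}{1+(\lambda-1)\prod_{w\in\partial v}(1-x_w)}+o_{\mathbb P}(1).$$
Likewise $\mu(c_v=0)=x_v(G)+o_{\mathbb P}(1)$. Test the identity of Step 1 against $\Theta$ and use Poisson size-biasing. This gives $\kappa(\lambda,\pi^0)=\alpha_*(d)$ almost surely.

By Lemma 11, the pair $(\lambda,\pi^0)$ is deterministic and does not depend on the subsequence. The recursion then determines every $\pi^k$.

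**Step 3: locality.** We use the two-copy argument of Aldous and Bandyopadhyay [AB]. Under $\pi^k$, let $h_k$ be the conditional mean of $X$ given the ball, and let $e_k$ be the mean conditional variance.

Two conditionally independent copies of $X$ form a coupling with $\delta=0$ and $\omega^2=2e_k$. The recursion maps this coupling to the corresponding one at depth $k+1$. By (18), $e_{k+1}\lesssim\rho^2d\,e_k$, so $e_k\le2^{-k}$.

The laws $\pi^k$ are consistent, so $h_k(\mathcal T)$ is a bounded martingale. Since $e_k\to0$, its limit has law $\pi_*$. ∎

## 6. Proofs of Theorems 2(a) and 1

Put $y=\log\lambda_*$. By (11) and Proposition 12, hypothesis (8) holds for every $\sqrt n\le R=o(n)$. So Lemma 8 applies with this $y$.

Now let $\sqrt n\ll R=o(n)$, and choose $s$ uniformly from $[m-2R,m-R]$, **independently of $G$**. Outside an event of probability $o(1)$, the law of $(G,s)$ has density at most $3$ with respect to the law used in Section 5 with parameter $3R$. So all the estimates of that section remain available. In particular, by (9), (11), (A) and the cavity rule,
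$$\Delta f_s=\log\big(1-(1-\lambda_*^{-1})x_vx_w\big)+o_{\mathbb P}(1),\tag{E}$$
$$f_s(G)-f_s(G-v)=\log\Big(1+(\lambda_*-1)\prod_{w\in\partial v}\big(1-x_w(G-v)\big)\Big)+o_{\mathbb P}(1).\tag{V}$$
Both increments are bounded by $Y+1$ in absolute value outside a negligible event.

### Proof of Theorem 2(a)

We compute the quadratic variation of the edge-exposure martingale. A similar strategy was used for random 2-SAT in [C+].

Let $\mathcal T,\mathcal T'$ be independent Galton–Watson trees, and put
$$J=\log\big(1-(1-\lambda_*^{-1})\,h(\mathcal T)h(\mathcal T')\big).$$
Retain each edge independently with probability $\tau$, and let $\mathcal T_\tau,\mathcal T'_\tau$ be the components of the roots. Define
$$\sigma_d^2=\frac d{2y^2}\int_0^1\mathbb E\Big[\big(\mathbb E[J\mid\mathcal T_\tau,\mathcal T'_\tau]\big)^2\Big]\,d\tau.\tag{19}$$
This is finite, and it is positive because $\mathbb EJ<0$.

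Give the vertex pairs independent uniform labels in $[0,1]$, and expose the pairs in increasing order of label. Let $\mathcal F_{vw}$ be generated by all the labels and the status of the pairs preceding $vw$. For fixed $s$, the Doob martingale of $f_s$ has increments
$$\big(\mathbf 1\{vw\in E(G)\}-p\big)\,\mathbb E[\Delta f_s\mid\mathcal F_{vw}].$$
Its predictable quadratic variation, divided by $n$, is
$$\frac{p(1-p)}n\sum_{vw}\big(\mathbb E[\Delta f_s\mid\mathcal F_{vw}]\big)^2.\tag{20}$$

Let $J_k$ be $J$ with $h_k$ in place of $h$. Let $g_k$ be the same function evaluated on the radius-$k$ balls about $v$ and $w$ in $G-vw$. By (E) and Proposition 12,
$$\lim_{k\to\infty}\limsup_n\ \mathbb E(\Delta f_s-g_k)^2=0.$$

Consider (20) with $g_k$ in place of $\Delta f_s$. If $vw$ has label $\tau$, the graph exposed before it has the local limit of $G(n,\tau p)$. Complete this graph in two conditionally independent ways. Near each of $v$ and $w$, the two completions converge locally to Galton–Watson trees that are conditionally independent given the exposed component of the root.

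Hence $\mathbb E[g_k\mid\mathcal F_{vw}]$ equals, up to $o_{\mathbb P}(1)$, the function $\mathbb E[J_k\mid\mathcal T_\tau,\mathcal T'_\tau]$ evaluated on the exposed balls. For disjoint pairs these bounded local quantities are asymptotically independent. So this version of (20) converges in $L^2$ to a constant, and that constant tends to $y^2\sigma_d^2$ as $k\to\infty$.

Take $R=A_n\sqrt n$ with $A_n\to\infty$ slowly, and let $k=k_n\to\infty$ slowly. By averaging over $s$, there is a deterministic $s_n\in[m-2R,m-R]$ with $\mathbb E(\Delta f_{s_n}-g_{k_n})^2\to0$. For this $s_n$, the quantity (20) tends to $y^2\sigma_d^2$ in probability.

The fourth moments of the martingale increments sum to $O_d(n)$, so the Lindeberg condition holds. The martingale central limit theorem gives
$$(f_{s_n}-\mathbb Ef_{s_n})/\sqrt n\Rightarrow\mathcal N(0,y^2\sigma_d^2).$$
By Lemma 8 at scale $\sqrt n$, we have $f_{s_n}=y(\alpha-s_n)+o_{\mathbb P}(\sqrt n)$. So $\alpha$ satisfies the claimed limit law with some deterministic centring. Finally, $(\alpha-\mathbb E\alpha)/\sqrt n$ is uniformly subgaussian by Azuma's inequality. We may therefore centre at the mean, and the variance converges. ∎

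### Proof of Theorem 1

**The value at $(\lambda_*,\pi_*)$.** We use the Aizenman–Sims–Starr scheme [ASS]. Let $G_j\sim G(j,d/j)$ and $M=\lfloor n^{2/3}\rfloor$, and consider $n\le j\le n+M$ with all parameters fixed in terms of $n$.

Start from $G(j,d/(j+1))$. Adding a new vertex produces $G_{j+1}$. Adding an asymptotically Poisson$(d/2)$ number of uniform edges produces $G_j$. In particular $|\mathbb E\alpha(G_{j+1})-\mathbb E\alpha(G_j)|\le d$.

Take $R=2dM$, with $s$ uniform on $[m-2R,m-R]$ as above. For each such $j$, whp $0\le\alpha(G_j)-s\le3R$. So (E) and (V) hold along every sequence $j=j(n)$ in this range, and hence uniformly in $j$. Adding a bounded number of uniform edges changes the law of the graph by $o(1)$ in total variation, so (E) applies to each added edge. By Proposition 12,
$$\mathbb Ef_s(G_{j+1})-\mathbb Ef_s(G_j)=y\,\Phi_d(\lambda_*,\pi_*)+o(1).$$

By Lemma 8, $f_s(G_j)=y(\alpha(G_j)-s)+o_{\mathbb P}(M)$. For fixed $s$, both $f_s$ and $\alpha$ have variance $O_d(n)=o(M^2)$ by Efron–Stein. So this relation also holds in expectation. Summing over $j$ gives
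$$\mathbb E\alpha(G_{n+M})-\mathbb E\alpha(G_n)=M\,\Phi_d(\lambda_*,\pi_*)+o(M).$$
Iterating $n\mapsto n+\lfloor n^{2/3}\rfloor$ yields $\alpha_*(d)=\Phi_d(\lambda_*,\pi_*)$.

**The upper bound for all $(\lambda,\pi)$.** This is the interpolation bound of [FL, PT]. We include a direct zero-temperature proof.

Fix $(\lambda,\pi)$ and now write $y=\log\lambda$. Let $(g_\gamma)$ be a Poisson process on $\mathbb R$ with intensity $ye^{-yg}\,dg$. A *field* is a sequence $(\zeta_\gamma)$ obtained by sampling $X\sim\pi$ and then independent Bernoulli$(X)$ variables. For $\tau\in[0,1]$, take independently:

- Poisson$(\tau dn/2)$ edges with independent uniform endpoints in $[n]$, where a loop forbids its vertex;
- Poisson$((1-\tau)dn)$ fields, each attached to a uniform vertex;
- Poisson$(\tau dn/2)$ pairs of independent fields.

Let $A_\gamma$ be the largest size of an independent set avoiding every vertex that carries a field with $\zeta_\gamma=1$, minus the number of pairs with $\zeta_\gamma=\zeta'_\gamma=1$. Put $\mathcal M(\tau)=\mathbb E\max_\gamma(g_\gamma+A_\gamma)$.

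Adding one object lowers each $A_\gamma$ by $0$ or $1$. Let $\mathcal I_z$ be the finite set of indices whose value $g_\gamma+A_\gamma$ is within $z$ of the maximum. Then the maximum falls by
$$\int_0^1\mathbf 1\{A_\gamma\text{ falls for every }\gamma\in\mathcal I_z\}\,dz.$$
Let $a_z$ be the fraction of vertices that lie in every optimal set for every $\gamma\in\mathcal I_z$, and let $b_z=\int x^{|\mathcal I_z|}\,\pi(dx)$. The event in the integral has conditional probability $a_z^2$ for an edge, $a_zb_z$ for an attached field, and $b_z^2$ for a pair. Differentiating the Poisson rates gives
$$\mathcal M'(\tau)=-\frac{dn}2\,\mathbb E\int_0^1(a_z-b_z)^2\,dz\le0.$$

Given the objects and their parameters $X$, the variables $A_\gamma$ are independent and identically distributed. By the Poisson marking theorem, adding them to the $g_\gamma$ shifts the maximum in law by $y^{-1}$ times the logarithm of the conditional mean of $\lambda^{A_\gamma}$.

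Let $G^*$ be the multigraph at $\tau=1$. The inequality $\mathcal M(1)\le\mathcal M(0)$ now reads
$$\mathbb E\alpha(G^*)+\frac{dn}{2y}\,\mathbb E\log\big(1-(1-\lambda^{-1})X_1X_2\big)\le\frac ny\,\mathbb E\log\big(1+(\lambda-1)P\big).$$
The graphs $G^*$ and $G(n,d/n)$ can be coupled to differ in $O_d(1)$ edges on average. Hence $\alpha_*(d)\le\Phi_d(\lambda,\pi)$. ∎
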